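\documentclass[12pt]{article}
\usepackage{a4,amssymb,amsmath}

\newtheorem{lem}{Lemma}
\newcommand{\bx}{\hspace*{\fill}$\square$}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\noindent
{\Large \bf Pluripolar sets with open projection are\\[1mm] pseudoconcave}\\
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\paragraph{{\large Abstract.}} We prove that a locally closed pluripolar
set in $\C^n\times\C$ on which the projection to $\C^n$ is open is
pseudoconcave. Thus every continuous multifunction with pluripolar graph
is analytic, with no restriction on its fibers. We also prove that a
finely continuous function with pluripolar graph is finely holomorphic,
and that a pluripolar topological surface in $\C^2$ is a complex curve.

\section{Introduction}

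A set $E\subset\C^N$ is {\em pluripolar} if it is locally contained in
the $-\infty$ locus of a plurisubharmonic function
$\varphi\not\equiv-\infty$. Josefson's theorem [J], which we use without
further mention, provides one such function on all of $\C^N$. A closed
subset $E$ of an open set $G\subset\C^N$ is {\em pseudoconcave} if each
of its points has a neighbourhood $W\subset G$ with $W\setminus E$
pseudoconvex.

Let $\pi:\C^n_z\times\C_w\to\C^n_z$ be the projection, and let
$E(z)=\{w:(z,w)\in E\}$ be the fibers of a set $E$. We call
$E\subset X\times\C$ a {\em continuous multifunction} on $X$ if its
fibers are nonempty, compact and depend continuously on $z\in X$ in the
Hausdorff metric. It is called {\em analytic} if $X$ is open and $E$ is
pseudoconcave. By a theorem of Hartogs, a single-valued analytic
multifunction is the graph of a holomorphic function.

Answering a question of Nishino, Shcherbina [Sh] proved that a continuous
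function on a domain in $\C^n$ is holomorphic if its graph is
pluripolar. He deduced the corresponding statement for continuous
multifunctions whose fibers have a bounded finite number of points (see
also Edigarian [E]). His proof rests on a linking argument, and he showed
by an example that the complement of a continuous multifunction may have
trivial first homology, so that the argument does not apply to it. One is
left with the following question:

\vskip0.4cm

{\em Is every pluripolar continuous multifunction analytic?}

\vskip0.4cm

Our main result shows that it is. In fact, the fibers need not even be
bounded.

\paragraph{Theorem 1.} {\em Let $E$ be a closed pluripolar subset of an
open set $G\subset\C^n_z\times\C_w$. If the map $\pi:E\to\C^n$ is open,
then $E$ is pseudoconcave. If the fibers of $E$ are polar, the converse
is also true.}

\vskip0.4cm

Every pluripolar set has polar fibers in suitable local coordinates
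(Lemma 5). Hence Theorem 1 is a necessary and sufficient condition for a
closed pluripolar set to be pseudoconcave.

\paragraph{Corollary 1.} {\em Let $E$ be a pluripolar continuous
multifunction on a domain $\Omega\subset\C^n$. Then $E$ is analytic and
all its fibers are polar. If $E(z)$ is finite for all $z$ in a
nonpluripolar set, then
\[
E=\{(z,w)\in\Omega\times\C: w^m+a_1(z)w^{m-1}+\dots+a_m(z)=0\}
\]
for some $m$ and some functions $a_1,\dots,a_m$ holomorphic in $\Omega$.}

\vskip0.4cm

For the opposite implication, from pseudoconcavity and polar fibers to
pluripolarity, we refer to Sadullaev [Sa]. The example in the last section
shows that the set $E$ of Corollary 1 need not contain the graph of a
continuous function over any disc.

The method also improves the single-valued theorem. Recall that the
{\em fine topology} of $\C$ is the weakest one in which all subharmonic
functions are continuous. A function on a finely open set is {\em finely
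holomorphic} if each point has a compact fine neighbourhood on which the
function is a uniform limit of rational functions.

\paragraph{Theorem 2.} {\em A function $f:U\to\C$ on a finely open set
$U\subset\C$ is finely holomorphic if and only if it is finely continuous
and its graph is pluripolar.}

\vskip0.4cm

The ``only if'' part is due to Edigarian, El Marzguioui and Wiegerinck
[EEW]. The ``if'' part was proved by Edigarian and Wiegerinck [EW] for
functions which are, finely locally, restrictions of $C^1$-functions on
$\C$, following earlier work of Edlund in the $C^2$ case. Theorem 2
removes the smoothness assumption.

\paragraph{Corollary 2.} {\em Let $\Omega$ be a domain in $\C^n$ and let
$f:\Omega\to\C$ be finely continuous in each variable separately. If the
graph of $f$ is pluripolar, then $f$ is holomorphic.}

\vskip0.4cm

Finally, we drop the assumption that the set is a graph. Ohsawa [O] proved
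that a closed $C^1$-submanifold of real codimension two with complete
K\"ahler complement, in particular a complete pluripolar one, is complex.
In the next statement the manifold need not be smooth or locally flat.

\paragraph{Theorem 3.} {\em Let $M$ be a pluripolar subset of $\C^{n+1}$
which is, in the induced topology, a manifold of dimension $2n$ without
boundary. Then $M$ is pseudoconcave. If $n=1$, then $M$ is a complex
analytic curve. If $n\geq2$ and $M$ has locally finite $2n$-dimensional
Hausdorff measure, then $M$ is a complex analytic hypersurface.}

\vskip0.4cm

We do not know whether the assumption on the measure is needed for
$n\geq2$.

\paragraph{Remark.} Lemmas 2 and 6 below are, respectively, a quantitative
and a cohomological version of the hull argument of [Sh]. The new step is
Lemma 4. If a fine lattice is removed from the base, then the universal
cover of what remains is organized like a tree, and on it a continuous
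multifunction has approximate continuous selections. Removing the lattice
does not change harmonic measure. The use of analytic discs whose
boundaries are controlled only in measure is in the spirit of Poletsky
[P].

\section{Preliminaries}

We write $\Delta$ for the unit disc, $\Gamma(g)$ for the graph of a
function $g$ and $\widehat K$ for the polynomial hull of a compact set
$K$. A plurisubharmonic function on $\C^N$ has the same maximum on
$\widehat K$ as on $K$ [H, Theorem 4.3.4]. The first lemma is due to
Alexander [A]; a proof can also be found in [Sh, Lemma 3].

\begin{lem}
Let $U$ be a bounded domain in $\C\times\R$ and let $g:bU\to\R$ be
continuous. Put $\Gamma(g)=\{(\zeta,x+ig(\zeta,x)):(\zeta,x)\in bU\}$.
Then for each $(\zeta,t)\in U$ there is a point
$(\zeta,w)\in\widehat{\Gamma(g)}$ with $\re w=t$.
\end{lem}

For $R>0$ let $Q=Q_R$ be the square $\{|\re w|\leq R,\ |\im w|\leq R\}$,
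and let $I_t$ be the segment $\{w\in Q:\re w=t\}$.

\begin{lem}
Let $f:\bar\Delta\to\operatorname{int}Q$ be continuous, and let $h$ be a
harmonic function on $\C$ with $h\geq\re f$ on $b\Delta$. Let $N>0$ and
let $\Phi$ be plurisubharmonic on $\C^2$, with $\Phi\leq0$ on
$\bar\Delta\times Q$ and
\[
\Phi(\zeta,f(\zeta))\leq-N\quad\mbox{whenever}\quad\re f(\zeta)>h(\zeta).
\]
If $h(0)<t<\re f(0)$, then there is $w\in I_t$ such that
\[
\Phi(0,w)\leq-\frac{N}{2R}\,(t-h(0)).
\]
\end{lem}

\paragraph{Proof.} By the minimum principle, $h>-R$ on $\bar\Delta$. Put
\[
U=\{(\zeta,x)\in\Delta\times\R:-R<x<\re f(\zeta)\},\qquad
g(\zeta,x)=\im f(\zeta).
\]
The set $\Gamma(g)$ over $bU$, and hence its hull, lies in the convex set
$\bar\Delta\times Q$. We claim that the plurisubharmonic function
\[
\Psi(\zeta,w)=\Phi(\zeta,w)+\frac{N}{2R}\,(\re w-h(\zeta))
\]
is nonpositive on $\Gamma(g)$. This is clear where $\re w\leq h(\zeta)$,
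in particular over the bottom and the lateral part of $bU$. All other
points of $\Gamma(g)$ belong to $\Gamma(f)$, and there $\Phi\leq-N$ and
$\re w-h(\zeta)\leq2R$. Thus $\Psi\leq0$ on $\widehat{\Gamma(g)}$. Since
$(0,t)\in U$, Lemma 1 gives $w\in I_t$ with $\Psi(0,w)\leq0$. \bx

\begin{lem}
A subharmonic function $\psi\not\equiv-\infty$ on $\C$ is bounded from
below on $I_t$ for almost every $t\in[-R,R]$.
\end{lem}

\paragraph{Proof.} The Riesz decomposition gives a finite positive measure
$\mu$ with compact support and a constant $C$ such that, for $w\in I_t$,
\[
\psi(w)\geq\int\log|w-a|\,d\mu(a)-C\geq\int\log|t-\re a|\,d\mu(a)-C.
\]
The right-hand side is a locally integrable function of $t$. \bx

\vskip0.5cm

Given a compact set $X\subset\C$, we fix bounded open sets
$X_1\Supset X_2\Supset\dots$ with smooth boundaries such that
$\bigcap X_j=X$. For a continuous real function $s$ on $\C$, let $H_js$ be
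the solution of the Dirichlet problem on $X_j$ with boundary values $s$.

\begin{lem}
Let $A$ be a continuous multifunction on $X$, let ${\cal N}$ be an open
neighbourhood of $A$ in $\C^2$ and let $(z_0,w_0)\in A$. Then for all
large $j$ the following holds. For each continuous $s:\C\to\R$ and each
$\delta>0$ there are a holomorphic polynomial $p$ and a continuous function
$f:\bar\Delta\to\C$ such that
\[
(p(0),f(0))=(z_0,w_0),\qquad (p(\zeta),f(\zeta))\in{\cal N}
\quad\mbox{for all }\zeta\in\bar\Delta,
\]
and
\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}s(p(e^{i\theta}))\,d\theta<H_js(z_0)+\delta.
\end{equation}
\end{lem}

\paragraph{Proof.} Since $A$ is compact, there is $\varepsilon>0$ such that
the closed bidisc of radius $\varepsilon$ about any point of $A$ lies in
${\cal N}$. By uniform continuity we can choose $0<\eta<\varepsilon/5$ so
that, for $x,x'\in X$,
\begin{equation}\label{step}
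|x-x'|\leq7\eta,\ \ w\in A(x)\quad\Longrightarrow\quad
\operatorname{dist}(w,A(x'))\leq\varepsilon.
\end{equation}
Let $j$ be so large that $X_j$ lies in the $\eta$-neighbourhood of $X$,
and let $V$ be the component of $X_j$ containing $z_0$.

Consider the square grid ${\cal G}$ with the vertices $z_0+\eta(\Z+i\Z)$,
and let $\Lambda$ be the set of centers of its squares. Radial projection
from these centers is a retraction $\rho:\C\setminus\Lambda\to{\cal G}$
with $|\rho(z)-z|\leq\eta$. The closed edges which meet
$\rho(V\setminus\Lambda)$ form a finite connected graph ${\cal G}_0$, all
of whose points are within $3\eta$ of $X$. For each vertex $v$ of
${\cal G}_0$ choose a nearest point $x_v\in X$. Then $x_{z_0}=z_0$, and
$|x_v-x_{v'}|\leq7\eta$ for adjacent vertices $v,v'$.

Let $p_0:\Delta\to V\setminus\Lambda$ be a holomorphic universal covering
map with $p_0(0)=z_0$, and let $\sigma:{\cal T}\to{\cal G}_0$ be the
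universal covering of the graph ${\cal G}_0$. Since $\Delta$ is simply
connected, there is a continuous map $\tilde\rho:\Delta\to{\cal T}$ with
$\sigma\circ\tilde\rho=\rho\circ p_0$. We regard the vertex
$o=\tilde\rho(0)$ as the root of the tree ${\cal T}$.

We define a function $F$ on the vertices of ${\cal T}$ by induction on the
distance from the root. Put $F(o)=w_0$. Any other vertex $\tau'$ has
exactly one neighbour $\tau$ closer to the root, and by (\ref{step}) we
can choose
\[
F(\tau')\in A(x_{\sigma(\tau')})\quad\mbox{with}\quad
|F(\tau')-F(\tau)|\leq\varepsilon.
\]
Extend $F$ affinely to the edges and put $f_0=F\circ\tilde\rho$. This is a
continuous function on $\Delta$ with $f_0(0)=w_0$. If $\tau$ is an
endpoint of an edge containing $\tilde\rho(\zeta)$, then
\[
|p_0(\zeta)-x_{\sigma(\tau)}|\leq\eta+\eta+3\eta<\varepsilon,\qquad
|f_0(\zeta)-F(\tau)|\leq\varepsilon.
\]
Hence $(p_0,f_0)$ maps $\Delta$ into ${\cal N}$.

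The bounded function $p_0$ has radial limits almost everywhere. None of
them lies in $V\setminus\Lambda$, because $p_0$ is a covering map. By the
theorem of F. and M. Riesz, they lie in the finite set $V\cap\Lambda$ only
on a set of measure zero. So almost all of them lie in $bV\subset bX_j$,
where $s=H_js$. As $(H_js)\circ p_0$ is harmonic, bounded convergence
gives
\[
\lim_{r\to1}\frac1{2\pi}\int_0^{2\pi}s(p_0(re^{i\theta}))\,d\theta
=H_js(z_0).
\]
It remains to take $r$ close to $1$, to put $f(\zeta)=f_0(r\zeta)$, and to
let $p$ be a Taylor polynomial of $p_0(r\zeta)$ of high degree. \bx

\begin{lem}
Near each point of a pluripolar set $E\subset\C^{n+1}$ there are
holomorphic coordinates $(z,w)$ in which $E$ is contained in
$\{\varphi=-\infty\}$, where $\varphi$ is plurisubharmonic on
$\C^n_z\times\C_w$ and $\varphi(z,\cdot)\not\equiv-\infty$ for every $z$.
\end{lem}

\paragraph{Proof.} Let $\psi\not\equiv-\infty$ be plurisubharmonic on
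$\C^{n+1}$ and equal to $-\infty$ on $E$. After an affine change of
variables, $\psi(0)>-\infty$ and the given point is $(0,\dots,0,1)$. The
map $(z,w)\mapsto(wz,w)$ is biholomorphic on $\{w\neq0\}$, and
$\varphi(z,w)=\psi(wz,w)$ satisfies $\varphi(z,0)>-\infty$ for all $z$.
\bx

\vskip0.5cm

The last lemma is needed only for Theorem 3. We use \v Cech cohomology with
complex coefficients; the index $c$ denotes compact supports.

\begin{lem}
Let $S\subset\C^2$ be compact and pluripolar, and let $K\subset\C^2$ be
nonempty, compact and convex. Then $H^k_c(S\setminus K)=0$ for $k\geq2$.
\end{lem}

\paragraph{Proof.} Put $Y=\widehat{S\cup K}$. Since $K$ is polynomially
convex and $S$ is pluripolar, the set $Y\setminus K$ is pluripolar [Sh,
Lemma 2]. It is therefore polar in $\R^4$ and has Hausdorff dimension at
most $2$, hence topological dimension at most $2$ [HW, Chapter VII]. So
$H^k_c$ vanishes on its locally closed subsets for $k\geq3$.

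By Browder's theorem [B], $H^2(Y)=0$ for every polynomially convex compact
set $Y\subset\C^2$. The exact sequence
$H^1(K)\to H^2_c(Y\setminus K)\to H^2(Y)$ gives $H^2_c(Y\setminus K)=0$.
As $S\setminus K$ is closed in $Y\setminus K$, the lemma follows from the
exact sequence
\[
H^2_c(Y\setminus K)\to H^2_c(S\setminus K)\to
H^3_c(Y\setminus(K\cup S))=0.
\]
\bx

\vskip0.3cm

For Theorem 2 we need three facts from Fuglede's fine potential theory.

\begin{itemize}
\item[(F1)] If $f$ is finely continuous on a finely open set $U$, then each
point of $U$ has a compact fine neighbourhood $X\subset U$ such that
$f|_X$ is continuous in the usual topology (the Brelot property, [F2]).
\item[(F2)] Polar sets are finely closed and have no fine interior points.
Harmonic functions are finely harmonic. A pointwise limit of a uniformly
bounded sequence of finely harmonic functions is finely harmonic. A finite,
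finely continuous function which is finely harmonic off a polar set is
finely harmonic [F1].
\item[(F3)] A function $f$ is finely holomorphic if and only if $f$ and
$zf$ are finely harmonic. On a usual open set, finely holomorphic functions
are holomorphic [F3].
\end{itemize}

\section{Proof of Theorems and Corollaries}

Theorems 1 and 2 both follow from a maximum principle over an arbitrary
compact set of the plane.

\paragraph{Proposition.} {\em Let $A$ be a continuous multifunction on a
compact set $X\subset\C$, and let $c\in\R$ be such that $A\cap\{\re w>c\}$
is pluripolar. Let $s:\C\to[c,\infty)$ be a continuous function with
$\re w\leq s(z)$ on $A$. Then there is a polar set $P$ such that
\[
\re w_0\leq\liminf_{j\to\infty}H_js(z_0)\qquad\mbox{for all }
(z_0,w_0)\in A\mbox{ with }z_0\notin P.
\]}

\paragraph{Proof.} Let $\varphi\not\equiv-\infty$ be plurisubharmonic on
$\C^2$ and equal to $-\infty$ on $A\cap\{\re w>c\}$. If
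$\varphi(z_1,w_1)>-\infty$, then the set
$P=\{z:\varphi(z,\cdot)\equiv-\infty\}$ lies in
$\{\varphi(\cdot,w_1)=-\infty\}$, so it is polar. Choose $R>|c|$ with
$A\subset\{|z|<R\}\times\operatorname{int}Q$, where $Q=Q_R$. Subtracting a
constant, we may assume that $\varphi\leq0$ on $\{|z|\leq R\}\times Q$.

Suppose that $(z_0,w_0)\in A$, $z_0\notin P$, and
\[
L=\liminf_{j\to\infty}H_js(z_0)<\re w_0.
\]
Note that $L\geq c$. By Lemma 3 there is $t\in(L,\re w_0)$ such that
$\varphi(z_0,\cdot)$ is bounded from below on $I_t$. Put
$\delta=(t-L)/5$. For $N>0$ let ${\cal N}$ be the set of points
$(z,w)\in\{|z|<R\}\times\operatorname{int}Q$ which satisfy both
\begin{itemize}
\item[(a)] $\re w<s(z)+\delta$, and
\item[(b)] $\varphi(z,w)<-N$ or $\re w<c+\delta$.
\end{itemize}
This is an open neighbourhood of $A$. Apply Lemma 4 with a large $j$ for
which $H_js(z_0)<L+\delta$, and let $p$ and $f$ be the resulting functions.
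Choose a harmonic polynomial $h$ with
\[
s\circ p+\delta\leq h\leq s\circ p+2\delta\qquad\mbox{on }b\Delta.
\]
By (a), $h\geq\re f$ on $b\Delta$. By (\ref{mean}),
$h(0)<L+4\delta=t-\delta$. Moreover, $h\geq c+\delta$ on $\bar\Delta$, so
(b) shows that $\varphi(p(\zeta),f(\zeta))<-N$ whenever
$\re f(\zeta)>h(\zeta)$. Lemma 2, applied to
$\Phi(\zeta,w)=\varphi(p(\zeta),w)$, now gives
\[
\inf_{w\in I_t}\varphi(z_0,w)\leq-\frac{N\delta}{2R}.
\]
Since $t$, $\delta$ and $R$ do not depend on $N$, this contradicts the
choice of $t$. \bx

\paragraph{Proof of Theorem 1.} We treat the two implications separately.

\paragraph{{\it 1. Openness implies pseudoconcavity.}} Let
$\varphi\not\equiv-\infty$ be plurisubharmonic on $\C^{n+1}$ and equal to
$-\infty$ on $E$. Take a point of $E$ as the origin. Since $\pi|_E$ is
open, there are $r>0$ and a ball $B\subset\C^n$ about $0$ such that
$B\times\{|w|\leq4r\}\subset G$ and $E(z)$ meets $\{|w|<r\}$ for every
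$z\in B$. Consider the compact subsets
\[
E^+(z)=E(z)\cup\{|w|\geq4r\}\cup\{\infty\},\qquad z\in B,
\]
of the Riemann sphere. They depend continuously on $z$: upper
semicontinuity holds because $E$ is closed, and lower semicontinuity
because $\pi|_E$ is open. Therefore
\[
d(z,w)=\min\{|w'-w|:w'\in E^+(z)\}
\]
is a continuous function on $W=B\times\{|w|<r\}$. It vanishes exactly on
$E\cap W$, and $d<2r$. We show that $-\log d$ is plurisubharmonic on
$W\setminus E$. Its maximum with a plurisubharmonic exhaustion function of
$W$ will then exhaust $W\setminus E$, as required.

Let $\lambda\mapsto(z(\lambda),w(\lambda))$ be a complex affine map which
sends $\bar\Delta$ into $W\setminus E$, and put
$d(\lambda)=d(z(\lambda),w(\lambda))$. We have to prove that $\log d(0)$ is
not less than the mean value of $\log d$ on $b\Delta$. Since $d$ is
continuous, we may translate the disc slightly and assume that
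$\varphi(z(0),\cdot)\not\equiv-\infty$. Real parts of polynomials are dense
in the real continuous functions on $b\Delta$, so it suffices to show that,
for every polynomial $q$,
\begin{equation}\label{crit}
|e^q|\leq d\ \mbox{ on }b\Delta\qquad\Longrightarrow\qquad
|e^{q(0)}|\leq d(0).
\end{equation}

Assume the left-hand side of (\ref{crit}). The sets
\[
A(\lambda)=\left\{\frac{e^{q(\lambda)}}{w'-w(\lambda)}:
w'\in E^+(z(\lambda))\right\},\qquad\lambda\in\bar\Delta,
\]
are the fibers of a continuous multifunction
$A\subset\bar\Delta\times\C_\omega$, and the maximum of $|\omega|$ on
$A(\lambda)$ is $|e^{q(\lambda)}|/d(\lambda)$. The function
$u(\lambda)=\max\{\re\omega:\omega\in A(\lambda)\}$ is continuous, and
$u\leq1$ on $b\Delta$. Adding an imaginary constant to $q$, we can arrange
that $u(0)=|e^{q(0)}|/d(0)$.

By the maximum principle, $|e^q|<2r$ on $\bar\Delta$. Hence the points $w'$
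with $|w'|\geq4r$, including $\infty$, give values $|\omega|\leq2/3$. It
follows that the function
\[
(\lambda,\omega)\mapsto
\varphi\bigl(z(\lambda),\,w(\lambda)+e^{q(\lambda)}/\omega\bigr)
\]
equals $-\infty$ on $A\cap\{\re\omega>1\}$. This function is
plurisubharmonic on $\C\times(\C\setminus\{0\})$, and it is not identically
$-\infty$ for $\lambda=0$. So $A\cap\{\re\omega>1\}$ is pluripolar.

We apply Proposition with $X=\bar\Delta$, $c=1$, and with $s=\max\{u,1\}$
on $\bar\Delta$, $s=1$ elsewhere. Then $H_js\equiv1$, and we get $u\leq1$
off a polar set. By continuity $u(0)\leq1$, which proves (\ref{crit}).

\paragraph{{\it 2. The converse.}} This part is classical. Let
$(a,b)\in E$. Since $E(a)$ is polar, it has zero length, and so it misses
almost every circle about $b$. Hence there are arbitrarily small products
$B\times D$ of a ball about $a$ and a disc about $b$ such that
\begin{equation}\label{box}
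\bar B\times\bar D\subset G,\qquad E\cap(\bar B\times bD)=\emptyset.
\end{equation}
The set of $z\in B$ with $E(z)\cap\bar D=\emptyset$ is open. If $E$ is
pseudoconcave, this set is also closed in $B$, by the continuity principle.
It does not contain $a$, so it is empty. Thus $\pi(E\cap(B\times D))=B$,
and $\pi|_E$ is open. \bx

\paragraph{Proof of Corollary 1.} A continuous multifunction is closed in
$\Omega\times\C$ and $\pi$ is open on it. So $E$ is analytic by Theorem 1.

We now use a theorem of Yamaguchi [Y] (see also [Sl] and [Au, Chapter
VII]), applied on complex lines. For an analytic multifunction, the
logarithm of the $k$-th diameter $\delta_k(E(z))$, $k\geq2$, is
plurisubharmonic or identically $-\infty$. The same is then true of the
decreasing limit $\log\operatorname{cap}E(z)$. Since $E$ is pluripolar,
$E(z)$ is polar for almost every $z$, and hence for every $z$.

If the fibers are finite over a nonpluripolar set, then for some $k$ they
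have fewer than $k$ points over a nonpluripolar set. There
$\delta_k(E(z))=0$, so $\delta_k(E(z))\equiv0$, and all fibers have fewer
than $k$ points. By [Sh, Corollary], a pluripolar continuous multifunction
with this property has the stated form. \bx

\paragraph{Proof of Theorem 2.} A finely holomorphic function is finely
continuous, and its graph is pluripolar by [EEW]. Conversely, let $f$ be
finely continuous with pluripolar graph. Given a point of $U$, choose a
compact fine neighbourhood $X$ as in (F1), and let $X'$ be its fine
interior. Let $g$ be any of the functions $f$, $if$, $zf$, $izf$. Since
$(z,w)\mapsto(z,zw)$ is biholomorphic on $\{z\neq0\}$, the graphs of $g$
and $-g$ over $X$ are pluripolar.

Extend $\re g$ from $X$ to a bounded continuous function $s$ on $\C$. Apply
Proposition, with $c=-\sup|s|$, first to the graph of $g$ and the function
$s$, and then to the graph of $-g$ and the function $-s$. This gives a
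polar set $P$ such that
\[
\lim_{j\to\infty}H_js(z)=\re g(z)\qquad\mbox{for }z\in X\setminus P.
\]
The functions $H_js$ are uniformly bounded and harmonic near $X$. By (F2),
$\re g$ is finely harmonic on $X'\setminus P$, and hence on $X'$. Thus $f$
and $zf$ are finely harmonic on $X'$, and $f$ is finely holomorphic there
by (F3). \bx

\paragraph{Proof of Corollary 2.} We may assume that $\Omega=\Delta^n$, and
we use induction on $n$. The case $n=1$ follows from Theorem 2 and (F3).
Let $n\geq2$, write $z=(z',z_n)$, and let $\varphi\not\equiv-\infty$ be a
plurisubharmonic function on $\C^{n+1}$ which is $-\infty$ on $\Gamma(f)$.
The sets
\[
P'=\{z':\varphi(z',\cdot,\cdot)\equiv-\infty\},\qquad
P=\{z_n:\varphi(\cdot,z_n,\cdot)\equiv-\infty\}
\]
are pluripolar. By induction, $f(z',\cdot)$ is holomorphic for
$z'\notin P'$ and $f(\cdot,z_n)$ is holomorphic for $z_n\notin P$. The
cross theorem [JP, Chapter 5] states, in this case, that such a function
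agrees off $P'\times P$ with a function $F$ holomorphic on $\Delta^n$. For
every $z'$ the finely continuous functions $f(z',\cdot)$ and $F(z',\cdot)$
coincide off the polar set $P$. By (F2) they coincide everywhere. \bx

\paragraph{Proof of Theorem 3.} Being locally compact, $M$ is closed in
some open set $G$. The statement is local, so we may use the coordinates
and the function $\varphi$ of Lemma 5. In particular, all fibers of $M$ are
polar.

We first show that $\pi|_M$ is open. Let $B\times D$ be a product as in
(\ref{box}) about an arbitrary point of $M$. We take it so small that
$M_0=M\cap(B\times D)$ is homeomorphic to an open subset of $\R^{2n}$. Then
$H^{2n}_c(M_0)\neq0$. It is enough to prove that $\pi(M_0)=B$.

Suppose that $z_1\in B\setminus\pi(M_0)$. Let $\beta:M_0\to\C{\mathbb
P}^{n-1}$ send $(z,w)$ to the complex line through $z_1$ and $z$. For a
line $\ell\ni z_1$, choose a fractional linear function $\zeta$ on $\ell$
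which has its pole at $z_1$ and maps the disc $\ell\cap B$ onto
$\{|\zeta|>1\}\cup\{\infty\}$. In the coordinates $(\zeta,w)$ the set
\[
S=M\cap((\ell\cap\bar B)\times\bar D)
\]
is a compact subset of $\C^2$. It is pluripolar, because
$\varphi\not\equiv-\infty$ on $\ell\times\C$. Moreover,
$\beta^{-1}(\ell)=S\setminus(\bar\Delta\times\bar D)$. By Lemma 6,
$H^k_c(\beta^{-1}(\ell))=0$ for $k\geq2$ and all $\ell$. These groups are
the stalks of the sheaves $R^k\beta_!\C$ in the Leray spectral sequence
[Br, Chapter IV]
\[
H^i(\C{\mathbb P}^{n-1},R^k\beta_!\C)\ \Longrightarrow\ H^{i+k}_c(M_0).
\]
Its terms therefore vanish unless $i\leq2n-2$ and $k\leq1$. This gives
$H^{2n}_c(M_0)=0$, a contradiction.

So $\pi|_M$ is open, and $M$ is pseudoconcave by Theorem 1. In addition,
$M_0$ is a continuous multifunction on $B$. By Corollary 1, it is an
analytic hypersurface as soon as almost all its fibers are finite.

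If $n=1$, then $\pi:M_0\to B$ is a continuous open map of surfaces with
totally disconnected fibers. By Sto\"\i low's theorem [St], such a map is
locally topologically equivalent to $\zeta\mapsto\zeta^k$. Its fibers are
thus discrete, and, being compact, they are finite. If $n\geq2$ and the
Hausdorff measure ${\cal H}^{2n}(M_0)$ is finite, then almost all fibers
are finite by Eilenberg's inequality
$\int^*_B\#M_0(z)\,d{\cal H}^{2n}(z)\leq C\,{\cal H}^{2n}(M_0)$. \bx

\section{Example}

The closed set $\{w=0\}\cup\{w=1,\ \re z\geq0\}$ is pluripolar but not
pseudoconcave, so openness cannot be omitted in Theorem 1. We now describe
a set to which Corollary 1 applies, but which has no continuous local
selections. The construction is that of Wermer [W]; its pluripolar version
is due to Levenberg [L].

\paragraph{Construction of the set $E$.} Let $a_1,a_2,\dots$ be distinct
points which are dense in $\Delta$. For $z\in\Delta$ put
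\[
E_k(z)=\Bigl\{\sum_{j=1}^k\pm\varepsilon_j\sqrt{z-a_j}\Bigr\},\qquad
E(z)=\Bigl\{\sum_{j=1}^\infty\pm\varepsilon_j\sqrt{z-a_j}\Bigr\},
\]
where all choices of signs are allowed and $E_0(z)=\{0\}$. The numbers
$\varepsilon_k>0$ are chosen inductively. The $2^{k-1}$ branches of
$E_{k-1}$ are distinct algebraic functions. So there is a circle
$\gamma_k\subset\Delta$ about $a_k$, of radius less than $1/k$, which has
$a_1,\dots,a_{k-1}$ in its exterior and over which these branches take
distinct values. If $\varepsilon_k$ is small, then $E_k(z)$ consists, for
all $z\in\gamma_k$, of $2^k$ points whose mutual distances are at least
some $\delta_k>0$. Taking each new $\varepsilon_j$ small enough, we also
ensure that
\begin{equation}\label{tail}
2\sum_{j\geq1}\varepsilon_j<1,\qquad
2\sum_{j>k}\varepsilon_j<\min\{\delta_k/3,\ e^{-4^k}\}\quad(k\geq1).
\end{equation}
As the uniform limit of the $E_k$, the set $E$ is a continuous
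multifunction on $\Delta$.

\paragraph{Claim 1.} {\it The set $E$ is pluripolar.}

\paragraph{Proof.} Let $P_k(z,w)$ be the polynomial obtained by multiplying
the $2^k$ factors $w-\sum_{j\leq k}\pm\varepsilon_j\sqrt{z-a_j}$. On
$\Delta\times\{|w|<3\}$ each factor has modulus less than $4$, so
\[
\varphi=\sum_{k=1}^\infty4^{-k}\log\bigl(|P_k|/4^{2^k}\bigr)
\]
is a series of negative plurisubharmonic functions there. It converges for
$|w|=2$, where $|P_k|\geq1$. On $E$ each term is at most $-1$, by
(\ref{tail}). \bx

\paragraph{Claim 2.} {\it The set $E$ does not contain the graph of a
continuous function over any disc.}

\paragraph{Proof.} Every disc in $\Delta$ contains one of the circles
$\gamma_k$. Suppose that $f$ is continuous on $\gamma_k$ and
$f(z)\in E(z)$. By (\ref{tail}), exactly one point of $E_k(z)$ lies within
$\delta_k/3$ of $f(z)$, and this point depends continuously on
$z\in\gamma_k$. But a circuit of $\gamma_k$ changes the sign of
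$\sqrt{z-a_k}$ and of no other root in $E_k$. So it returns no point of
$E_k(z)$ to itself, a contradiction. \bx

\end{document}
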